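\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbf A}
\newcommand{\K}{\mathcal K}
\newcommand{\Hc}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\diver}{div}

\title[Sharp self-improving property]{The sharp self-improving property of fast diffusion and doubly nonlinear systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the exponents $m>0$ for which every weak solution to a system of porous medium type has a higher integrable gradient $Du^m$. This happens if and only if $m\ge\frac{(n-2)_+}{n+2}$. Below this value the property fails even for the homogeneous fast diffusion equation. It is restored as soon as $u$ is integrable to some power larger than $m+1$, with an optimal relation between the two exponents. Solutions may be unbounded, and no diagonal structure is assumed. The results hold for doubly nonlinear systems with any growth exponent $p>1$. The proof uses no intrinsic cylinders: it follows in time a distance between the solution and a set of Lipschitz functions.
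\end{abstract}

\maketitle

\section{Introduction and main results}

This paper concerns the integrability of $|Du^m|$ for parabolic systems modelled on the porous medium equation
\begin{equation}\label{PME}\tag{PME}
u_t-\Delta u^m=0,\qquad m>0,
\end{equation}
known for $m<1$ as the \emph{fast diffusion equation}. The notion of weak solution provides $Du^m\in L^2_\loc$. Gianazza \& Schwarzacher \cite{GS2} proved that in fact $Du^m\in L^{2+\eps}_\loc$, for nonnegative solutions to equations with measurable coefficients and a bounded right-hand side, when $\frac{(n-2)_+}{n+2}<m<1$. Our purpose is to describe what happens for every $m>0$.

The argument does not depend on quadratic growth, so we take as a model the doubly nonlinear equation
\begin{equation}\label{model}
u_t-\diver\big(|Du^m|^{p-2}Du^m\big)=0,\qquad m>0,\quad p>1.
\end{equation}
It contains \eqref{PME} for $p=2$, the parabolic $p$-Laplacian for $m=1$, and Trudinger's equation for $m=\frac1{p-1}$. Its critical exponent is
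\[
m_c:=\frac{(n-p)_+}{n(p-1)+p},
\]
which equals $\frac{(n-2)_+}{n+2}$ when $p=2$.

Let $E\subset\R^n$, $n\ge2$, be open, and let $E_T=E\times(0,T)$. For $y\in\R^N$, $N\geq 1$, and $\alpha>0$ we write $y^\alpha=|y|^{\alpha-1}y$. We study solutions $u\colon E_T\to\R^N$ to
\begin{equation}\label{system}
u_t-\diver\A(x,t,u,Du^m)=0\qquad\text{weakly in }E_T,
\end{equation}
where, for constants $0<\nu\le L$ and a nonnegative $F\in L^p_\loc(E_T)$,
\begin{equation}\label{structure}
\begin{aligned}
\A(x,t,u,\xi)\cdot\xi&\ge\nu|\xi|^p-F(x,t)^p,\\
|\A(x,t,u,\xi)|&\le L|\xi|^{p-1}+F(x,t)^{p-1}.
\end{aligned}
\end{equation}
Source terms are included. Indeed, a right-hand side $\diver\mathbf f$ can be moved into $\A$, at the price of halving $\nu$ and enlarging $F$ by a multiple of $F+|\mathbf f|^{1/(p-1)}$. A bounded function, as in \cite{GS2}, is locally the divergence of a bounded field.

\subsection{Weak solutions}
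We call
\[
u\in C^0_\loc\big(0,T;L^{m+1}_\loc(E;\R^N)\big)\quad\text{with}\quad u^m\in L^p_\loc\big(0,T;W^{1,p}_\loc(E;\R^N)\big)
\]
a \emph{local, weak solution} to \eqref{system}--\eqref{structure} if $\A(x,t,u,Du^m)$ is measurable and
\[
\iint_{E_T}-u\cdot\phi_t+\A(x,t,u,Du^m)\cdot D\phi\,dxdt=0\qquad\text{for all }\phi\in C_0^\infty(E_T;\R^N).
\]
Our two main results are the following.

\begin{thm}[Local higher integrability]\label{thm:main}
Let $m>0$ and $p>1$. There is $\eps_o>0$, depending only on $n,N,m,p,\nu,L$, with the following property. Let $1<s\le1+\eps_o$, and let $u$ be a local, weak solution to \eqref{system}--\eqref{structure} with $F\in L^{ps}_\loc(E_T)$. Assume that either
\begin{enumerate}
\item[(i)] $m\ge m_c$, or
\item[(ii)] $m<m_c$ and $|u|\in L^{(m+1)s}_\loc(E_T)$.
\end{enumerate}
Then
\[
u^m\in L^{ps}_\loc\big(0,T;W^{1,ps}_\loc(E;\R^N)\big).
\]
\end{thm}

\begin{thm}[Sharpness]\label{thm:sharp}
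Let $0<m<m_c$, so that $s_*:=\frac{n(m+1-mp)}{p(m+1)}>1$, and let $1\le s<s_*$. There are a ball $E\supset[0,1]^n$, a time $T>0$, and a nonnegative weak solution $u\in L^\infty(0,T;L^{(m+1)s}(E))$ to the scalar equation \eqref{model}, such that
\[
\int_{[0,1]^n}|Du^m(x,t)|^{p\sigma}\,dx=\infty\qquad\text{for all $\sigma>s$ and a.e. $t\in(0,T)$.}
\]
\end{thm}

The choice $s=1$ in Theorem~\ref{thm:sharp} shows that the range in (i) cannot be enlarged. The other values show that the exponent in (ii) cannot be lowered when $s\le s_*$.

Theorem~\ref{thm:main} rests on a quantitative estimate, Theorem~\ref{thm:quant}, which holds for all $m$ and $p$ on cylinders of arbitrary shape. It says that the usual energy estimate remains true when the integrands are raised to the power $s$. In particular, it has no scaling deficit.

\subsection{Novelty and Significance}
Higher integrability by means of reverse H\"older inequalities goes back to Meyers \& Elcrat \cite{ME} for elliptic systems, and to Giaquinta \& Struwe \cite{GSt} for parabolic ones. Kinnunen \& Lewis \cite{KL1} treated the case $m=1$, $p>\frac{2n}{n+2}$, with cylinders whose shape depends on $|Du|$. For the porous medium equation the shape has to depend on $u$. This was achieved by Gianazza \& Schwarzacher, in \cite{GS1} for $m>1$ and in \cite{GS2} for $m_c<m<1$. The corresponding results for systems are in \cite{BDKoS,BDS}.

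The work closest to ours is by B\"ogelein, Duzaar, Gianazza \& Liao \cite{BDGL1}, who reached the range $m\le m_c$ for $p=2$. They first show that $u$ is locally bounded. To this end they assume that $|u|\in L^r_\loc$ for some $r>\frac{n(1-m)}2$, that the right-hand side is the divergence of a field integrable to a power larger than $n+2$, and that $\A$ satisfies a sign condition of diagonal type. They treat the sub-critical $p$-Laplacian under analogous assumptions in \cite{BDGL2}. Li \cite{Li} proves boundedness and higher integrability in part of the sub-critical range of doubly nonlinear systems, again under an extra integrability assumption.

We go beyond these results in four respects.
\begin{itemize}
\item For $m<m_c$, any power of $u$ above the energy exponent $m+1$ suffices, whereas \cite{BDGL1,BDGL2} need a power above $(m+1)s_*$. Likewise, any power of $F$ above $p$ suffices, and the sign condition is dropped. Unbounded solutions are therefore covered.
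\item For $m=m_c$, no extra assumption on $u$ is needed. This includes systems with the exponent $m=\frac{n-2}{n+2}$ of the Yamabe flow, and $p$-Laplace systems with $p=\frac{2n}{n+2}$. The latter case is left open in \cite{BDGL2}, where the assumption is removed for the scalar model equation.
\item For every $m<m_c$, self-improvement fails for the model equation itself. The homogeneous examples in \cite{BDGL1,BDGL2} have a positive gain, which tends to zero at the critical exponent. Their examples without any gain have a source term of borderline integrability.
\item All pairs $(m,p)$ are admitted. For Trudinger's system the result was known when $\frac{2n}{n+2}<p<\frac{2n}{(n-2)_+}$, see \cite{BDKiS}, and \cite{MSS} for related doubly nonlinear systems. Saari \& Schwarzacher \cite{SS} removed the upper bound for positive scalar solutions, and recorded the case of systems as open. Theorem~\ref{thm:main}(i) gives it for all $p>1$.
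\end{itemize}

The proof does not use a covering. For a level $\lambda$ and a time $t$, we minimize a relative entropy between $u^m(\cdot,t)$ and the $\lambda$-Lipschitz functions. The main point is that every minimizer is a \emph{Lipschitz truncation}: it coincides with $u^m$ where the maximal function of $|Du^m|$ is small compared with $\lambda$ (Proposition~\ref{prop:trunc}). When the minimum value is differentiated in time, the motion of the minimizer does not contribute. Hence we never need a relation between the scales of space and time. A modification of the entropy (Lemma~\ref{lem:entropy}) prevents tall peaks of $u$ from moving the minimizer, and this is what allows arbitrarily small $m$.

Several ingredients are classical. Lipschitz truncation is due to Acerbi \& Fusco \cite{AF}. Testing with it and integrating against a power of the level is an idea of Lewis \cite{Lew}, whose parabolic version, built on intrinsic Whitney coverings, is in \cite{KL2}. The unmodified entropy and the convexity proof of the chain rule come from Alt \& Luckhaus \cite{AL}, and the differentiation of a minimum is Danskin's argument \cite{Dan}. Section~\ref{sec:sol} combines Moser's iteration with the smallness of tails, in the spirit of Brezis \& Kato \cite{BK}. The persistence of local mass in Section~\ref{sec:sharp} is akin to an estimate of Herrero \& Pierre \cite{HP}.

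\section{Preliminaries}

\subsection{Notation}
Throughout, we set
\[
q=\frac1m,\qquad v=u^m,\qquad\text{so that}\qquad u=v^q,\quad|u|^{m+1}=|v|^{q+1}.
\]
If $p<n$, the condition $m\ge m_c$ means $q+1\le\frac{np}{n-p}$. We abbreviate $\A(x,t,u,Dv)$ to $\A$, and write $\hat y=y/|y|$ for $y\ne0$. Cylinders are denoted by $Q_{S,R}=B_R(x_o)\times(t_o-S,t_o+S)$.

Once $Q_{2S,2R}\Subset E_T$ is fixed, we let $Q_a=Q_{aS,aR}$. For $1\le a<b\le2$ we use the cut-off functions on $Q_b$
\begin{equation}\label{cutoff}
\eta(x)=\min\Big\{1,\frac{bR-|x-x_o|}{(b-a)R}\Big\},\qquad
\zeta(t)=\min\Big\{1,\frac{bS-|t-t_o|}{(b-a)S}\Big\}.
\end{equation}
Note that $\eta$ is concave. If $g$ is defined on a ball, $Mg$ is the centered Hardy--Littlewood maximal function of its extension by zero. It always acts in the space variables only.

\subsection{Constants and data}
The \emph{data} are $n,N,m,p,\nu,L$. Unless stated otherwise, $c\geq 1$ depends only on the data and may vary between occurrences. We write $f\sim g$ if $c^{-1}f\le g\le cf$.

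\subsection{Auxiliary results}
For $y,z\in\R^N$, not both zero, we have the elementary relations (cf. \cite[Lemma~8.3]{Giu})
\begin{equation}\label{algebra}
\begin{gathered}
\int_0^1|z+\sigma(y-z)|^{q-1}d\sigma\sim(|y|+|z|)^{q-1},\\
(y^q-z^q)\cdot(y-z)\sim|y^q-z^q||y-z|\sim(|y|+|z|)^{q-1}|y-z|^2.
\end{gathered}
\end{equation}
We also use the iteration lemma \cite[Lemma~6.1]{Giu}: if $\Phi\ge0$ is bounded on $[1,2]$, and $\Phi(a)\le\frac12\Phi(b)+X(b-a)^{-\alpha}$ for all $1\le a<b\le2$, then $\Phi(1)\le c(\alpha)X$.

\begin{lemma}\label{lem:chain}
Let $B$ be a ball and $I$ a bounded open interval. Let $u\in C^0(\bar I;L^{m+1}(B))$ solve \eqref{system}--\eqref{structure} in $B\times I$, with $v\in L^p(I;W^{1,p}(B))$ and $F\in L^p(B\times I)$. Let $\Hc(x,y)$ be continuous on $\bar B\times\R^N$, convex and $C^1$ in $y$, and suppose that $D_y\Hc(x,y)=\Psi(x,y^m)$ with $\Psi$ Lipschitz. Let $\eta\ge0$ be Lipschitz on $\bar B$ and vanish on $\partial B$. Then $e(t)=\int_B\eta\,\Hc(x,u(x,t))\,dx$ is absolutely continuous on $\bar I$, and
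\[
e'(t)=-\int_B\A\cdot D\big[\eta\,\Psi(x,v)\big]\,dx\qquad\text{for a.e. }t\in I.
\]
If $v\in L^p(I;W^{1,p}_0(B))$ and $\Psi(\cdot,0)=0$, one may also take $\eta\equiv1$.
\end{lemma}

\begin{proof}
Since $|\Hc(x,y)|\le C(1+|y|^{m+1})$, the function $e$ is continuous. For $h\ne0$ let $\A_h(t)=\frac1h\int_t^{t+h}\A\,d\tau$. The weak formulation gives
\begin{equation}\label{slices}
\int_B\big(u(t+h)-u(t)\big)\cdot\phi\,dx=-h\int_B\A_h(t)\cdot D\phi\,dx
\end{equation}
for $\phi\in C_0^\infty(B;\R^N)$, and by density for $\phi\in W_0^{1,p}\cap L^{q+1}$. For a.e. $t$ we may choose $\phi(t)=\eta\Psi(\cdot,v(t))$, and convexity yields
\[
e(t+h)-e(t)\ge-h\int_B\A_h(t)\cdot D\phi(t)\,dx.
\]
As $h\to0$, we have $\A_h\to\A$ in $L^{p/(p-1)}$, locally in time. Divide by $h$, and let first $h\downarrow0$ and then $h\uparrow0$. This gives the two inequalities which make up $e'=-\int_B\A\cdot D\phi\,dx$ in the sense of distributions. The right-hand side belongs to $L^1(I)$.
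\end{proof}

\section{Constructing Proper Truncations}
The equation plays no role in this section, and $v$ denotes a generic vector or function.

\subsection{A modified entropy}
Fix a smooth, nonincreasing $\vartheta\colon[0,\infty)\to(0,1]$ with $\vartheta=1$ on $[0,1]$ and $\vartheta(\tau)=\tau^{-q}$ for $\tau\ge2$. Let $\vartheta_1(\tau)=-\tau\vartheta'(\tau)\ge0$. Then
\begin{equation}\label{theta}
\vartheta(\tau)\sim\min\{1,\tau^{-q}\},\qquad\vartheta_1+\tau|\vartheta_1'|\le c\,\vartheta,\qquad\vartheta_1=0\ \text{ on }[0,1].
\end{equation}
For $K\ge2$ and $v,w\in\R^N$ define
\[
H(v,w)=\frac q{q+1}|v|^{q+1}-\vartheta\Big(\frac{|v|}{K|w|}\Big)\,v^q\cdot w+\frac1{q+1}|w|^{q+1},
\]
where the middle term is zero if $w=0$. With $\vartheta\equiv1$ this would be the usual relative entropy. Let $\gamma=\min\{1,q\}$.

\begin{lemma}\label{lem:entropy}
One can fix $K$, depending only on the data, so that the following holds.
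\begin{enumerate}
\item[(a)] $H(v,v)=0$, and $H(v,w)\sim(|v|+|w|)^{q-1}|v-w|^2$ for $v\neq w$.
\item[(b)] The function $y\mapsto H(y^m,w)$ is convex and $C^1$, with gradient $y^m-P(y^m,w)$. Here $P(w,w)=w$, $P(v,0)=0$, and
\[
|P(v_1,w_1)-P(v_2,w_2)|\le\frac\nu{2L}|v_1-v_2|+c|w_1-w_2|.
\]
\item[(c)] The function $w\mapsto H(v,w)$ is $C^1$. Its gradient $G(v,w)$ satisfies
\[
|G(v,w)|\le c|w|^q,\qquad G(v,w)\cdot(w-v)\ge0.
\]
\item[(d)] If $z\in\R^N$, $h>0$ and $|w-z|\le h$, then
\[
|G(v,w)-G(z,w)|\le c\,(|z|+h)^{q-1}h\Big[\frac{|v-z|}h+\Big(\frac{|v-z|}h\Big)^\gamma\Big].
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\tau=|v|/(K|w|)$, and evaluate $\vartheta,\vartheta_1$ at $\tau$. For $w\ne0$, differentiation gives
\begin{align*}
P(v,w)&=\vartheta\,w-m\,\vartheta_1\,(\hat v\cdot w)\,\hat v,\\
G(v,w)&=w^q-\vartheta\,v^q-\vartheta_1\,(v^q\cdot\hat w)\,\hat w.
\end{align*}
By \eqref{theta}, $|P|\le c|w|$ and $|G|\le cK^q|w|^q$. Hence both extend continuously by zero to $w=0$, and $H(v,\cdot)$ is $C^1$. It suffices to consider $w\ne0$ below. Until $K$ is fixed, $c$ does not depend on it.

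(a) If $\tau\le1$, then with $v_\sigma=v+\sigma(w-v)$ we have
\[
H(v,w)=\int_0^1(v_\sigma^q-v^q)\cdot(w-v)\,d\sigma\sim|w-v|^2\int_0^1\sigma\,(|v|+\sigma|w-v|)^{q-1}d\sigma
\]
by \eqref{algebra}, and the claim follows. If $\tau>1$, then $|H(v,w)-\frac q{q+1}|v|^{q+1}|\le\frac2K|v|^{q+1}$. For large $K$, both sides in (a) are thus comparable to $|v|^{q+1}$.

(b) We have $P=w$ for $\tau\le1$. For $\tau>1$, \eqref{theta} gives $|D_vP|\le c|w|/|v|\le c/K$ and $|D_wP|\le c$. This proves the Lipschitz estimate for large $K$. Moreover, by \eqref{algebra},
\[
\big(v_1-P(v_1,w)-v_2+P(v_2,w)\big)\cdot(v_1^q-v_2^q)\ge\Big(\frac1c-\frac cK\Big)|v_1-v_2||v_1^q-v_2^q|\ge0
\]
for large $K$. So the gradient of $y\mapsto H(y^m,w)$ is monotone, and the function is convex.

(c) If $\tau\le1$, then $G=w^q-v^q$, and the sign is clear. Let $\tau>1$. We use $(v^q\cdot\hat w)(\hat w\cdot v)\ge0$, $|w|\le|v|/K$, and $|w|^q\le cK^{-q}\vartheta|v|^q$, to get
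\begin{align*}
G(v,w)\cdot(w-v)&\ge\vartheta|v|^{q+1}-(\vartheta+\vartheta_1)|v|^q|w|-|w|^q|v|\\
&\ge\vartheta|v|^{q+1}\big(1-cK^{-1}-cK^{-q}\big).
\end{align*}
This is nonnegative for large $K$. We now fix $K$.

(d) By \eqref{theta}, $|D_vG|\le c\,\vartheta|v|^{q-1}$ for $v\ne0$. If $q\ge1$, this is at most $c|w|^{q-1}\le c(|z|+h)^{q-1}$, and (d) follows. If $q<1$, we use $\vartheta\le1$ and integrate along the segment from $z$ to $v$. With $Y=|v-z|/h>0$, \eqref{algebra} gives
\[
|G(v,w)-G(z,w)|\le c\,(|z|+Yh)^{q-1}Yh\le c\,(|z|+h)^{q-1}h\,Y\min\{1,Y\}^{q-1},
\]
and $Y\min\{1,Y\}^{q-1}\le Y+Y^q$.
\end{proof}

\subsection{Minimizers are Lipschitz truncations}
For a ball $B\subset\R^n$ and $k,\lambda>0$ let
\[
\K=\big\{w\in W^{1,\infty}(B;\R^N):\ |w|\le k,\ |Dw|\le\lambda\ \text{ a.e.}\big\}.
\]
This is a compact subset of $C^0(\bar B;\R^N)$.

\begin{proposition}\label{prop:trunc}
There is $\delta\in(0,1)$, depending only on the data, with the following property. Let $\eta$ be continuous and concave on $\bar B$, and positive in $B$. Let $v\in W^{1,1}\cap L^{q+1}(B;\R^N)$, and let $w$ minimize $\int_B\eta\,H(v,w)\,dx$ over $\K$. Then
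\[
w=v\qquad\text{a.e. in }\ \big\{x\in B:\ |v(x)|\le k,\ M|Dv|(x)\le\delta\lambda\big\}.
\]
\end{proposition}

\begin{proof}
Let $d\mu=\eta\,dx$, and let $U_r(x)=B\cap B_r(x)$ for $x\in\bar B$. Concavity gives $\eta(x+\sigma(y-x))\ge\sigma\eta(y)$ for $x,y\in\bar B$ and $0<\sigma\le1$. Integrating this in $y$, or in $x$ with $\sigma=\frac12$, we find
\begin{equation}\label{doubling}
\mu(U_{\sigma r}(x))\ge\sigma^{n+1}\mu(U_r(x)),\qquad|U_r(x)|\sup_{U_r(x)}\eta\le2^{n+1}\mu(U_r(x)).
\end{equation}
Let $x_o\in B$ be a Lebesgue point of $v$ such that $z:=v(x_o)$ satisfies $|z|\le k$, and $M|Dv|(x_o)\le\delta\lambda$. Then
\begin{equation}\label{poincare}
\frac1{|U_r(x_o)|}\int_{U_r(x_o)}|v-z|\,dx\le c\,\delta\lambda r\qquad\text{for all }r>0.
\end{equation}
Indeed, it suffices to consider $r\le\operatorname{diam}B$. Then the sets $U_{2^{-i}r}(x_o)$ are convex, with measure comparable to $(2^{-i}r)^n$, and \eqref{poincare} follows by summing Poincar\'e's inequality over $i\ge0$.

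We assume that $w(x_o)\ne z$, and derive a contradiction for small $\delta$.

\smallskip\noindent\textbf{Step 1: A competitor.}
Let $\ell=n+q+4$. The compact set
\[
\{x\in\bar B:\ \ell|w(x)-z|\ge\lambda|x-x_o|\}
\]
contains $x_o$. Let $x_1$ maximize $|w-z|$ on it, and define $\rho>0$ by $|w(x_1)-z|=\lambda\rho/\ell$. Then $|x_1-x_o|\le\rho$, and
\begin{equation}\label{cone}
|w(x)-z|\le\frac\lambda\ell\max\{\rho,|x-x_o|\}\qquad\text{for all }x\in\bar B.
\end{equation}
Set
\[
\chi(x)=\min\Big\{1,\Big(\frac{2\rho}{|x-x_o|}\Big)^\ell\Big\},\qquad\tilde w=w+\chi\,(z-w).
\]
We have $D\chi=0$ in $B_{2\rho}(x_o)$, and $|D\chi|=\ell\chi/|x-x_o|$ outside. Hence $|z-w||D\chi|\le\lambda\chi$ by \eqref{cone}, and
\[
|D\tilde w|\le(1-\chi)\lambda+\lambda\chi=\lambda.
\]
Since also $|\tilde w|\le k$, we have $\tilde w\in\K$, and therefore $\int_B[H(v,\tilde w)-H(v,w)]\,d\mu\ge0$. With $w_\sigma=w+\sigma(z-w)$, this can be written as
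\begin{align*}
(I)&:=\int_B\big[H(z,w)-H(z,\tilde w)\big]d\mu\\
&\le\int_B\int_0^{\chi(x)}\big[G(v,w_\sigma)-G(z,w_\sigma)\big]\cdot(z-w)\,d\sigma\,d\mu=:(II).
\end{align*}
We compare both sides with $\omega(h)=(|z|+h)^{q-1}h^2$. This function is increasing, and $\omega(\Lambda h)\le\Lambda^{q+2}\omega(h)$ for $\Lambda\ge1$.

\smallskip\noindent\textbf{Step 2: Lower bound for $(I)$.}
By Lemma~\ref{lem:entropy}(c), the function $\sigma\mapsto H(z,w_\sigma)$ is nonincreasing on $[0,1]$. Thus the integrand of $(I)$ is nonnegative. On $U_{\rho/(2\ell)}(x_1)\subset B_{2\rho}(x_o)$ we have $\tilde w=z$ and $|w-z|\ge\lambda\rho/(2\ell)$. There the integrand is at least $c^{-1}\omega(\lambda\rho)$, by Lemma~\ref{lem:entropy}(a). Since $U_\rho(x_o)\subset U_{2\rho}(x_1)$, \eqref{doubling} gives
\[
(I)\ge c^{-1}\omega(\lambda\rho)\,\mu(U_\rho(x_o)).
\]

\smallskip\noindent\textbf{Step 3: Upper bound for $(II)$.}
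For $j\ge0$ let $U^j=U_{2^j\rho}(x_o)$, $h_j=2^j\lambda\rho$ and $Y_j=|v-z|/h_j$. Let $U^{-1}=\emptyset$. On $U^j\setminus U^{j-1}$ we have $\chi\le2^{(2-j)\ell}$, and $|w_\sigma-z|\le|w-z|\le h_j$ by \eqref{cone}. Lemma~\ref{lem:entropy}(d) yields
\[
(II)\le c\sum_{j\ge0}2^{-j\ell}\omega(h_j)\int_{U^j}(Y_j+Y_j^\gamma)\,d\mu.
\]
By the second inequality in \eqref{doubling}, \eqref{poincare} and Jensen's inequality, the last integral is at most $c\,\delta^\gamma\mu(U^j)$. The first inequality in \eqref{doubling} then gives
\[
(II)\le c\,\delta^\gamma\omega(\lambda\rho)\,\mu(U^0)\sum_{j\ge0}2^{j(q+2+n+1-\ell)}\le c\,\delta^\gamma\omega(\lambda\rho)\,\mu(U_\rho(x_o)).
\]
If $\delta$ is small in terms of the data, this contradicts $(I)\le(II)$.
\end{proof}

\section{Energy Estimates on Level Sets}
Let $u$ be a local, weak solution to \eqref{system}--\eqref{structure}, and let $v=u^m$. Fix $Q_{2S,2R}\Subset E_T$ and $1\le a<b\le2$, and write $Q_b=B\times I$. On $Q_b$ define
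\begin{equation}\label{VW}
V=\bigg(\frac{|v|^{q+1}}{(b-a)S}+\frac{|v|^p}{(b-a)^pR^p}\bigg)^{\frac1p},\qquad W=\max\big\{V,\ \delta^{-1}M(|Dv|\mathbf 1_B)\big\},
\end{equation}
with $\delta$ from Proposition~\ref{prop:trunc}. Then $|Dv|\le W$ a.e., and $W\in L^p(Q_b)$.

\begin{proposition}\label{prop:level}
For every $\lambda>0$,
\[
\iint_{Q_a\cap\{W>\lambda\}}|Dv|^p\,dxdt\le c\iint_{Q_b\cap\{W>\lambda\}}\big[W^{p-1}(\lambda+V)+F^p\big]\,dxdt.
\]
\end{proposition}

\begin{proof}
Define $k>0$ by
\[
\frac{k^{q+1}}{(b-a)S}+\frac{k^p}{(b-a)^pR^p}=\lambda^p,
\]
so that $V\le\lambda$ if and only if $|v|\le k$. Let $\K$ be the class associated with $B$, $k$, $\lambda$, and take $\eta,\zeta$ from \eqref{cutoff}. For $w\in\K$ set
\[
e_w(t)=\int_B\eta\,H(v(t),w)\,dx,\qquad d_w(t)=-\int_B\A\cdot D\big[\eta\,(v-P(v,w))\big](t)\,dx.
\]
By Lemma~\ref{lem:entropy}(c), $e_w(t)$ is continuous in $w$, so we may define
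\[
e(t)=\min_{w\in\K}e_w(t).
\]

\smallskip\noindent\textbf{Step 1: The derivative of $e$.}
Lemmas~\ref{lem:chain} and \ref{lem:entropy}(b) give
\begin{equation}\label{primitive}
e_w(t_2)-e_w(t_1)=\int_{t_1}^{t_2}d_w(t)\,dt\qquad\text{for all }w\in\K,\ t_1,t_2\in\bar I.
\end{equation}
Lemma~\ref{lem:entropy}(b) also gives
\begin{equation}\label{DP}
|P(v,w)|\le ck,\qquad\big|D[P(v,w)]\big|\le\frac\nu{2L}|Dv|+c\lambda.
\end{equation}
Hence $\sup_{w\in\K}|d_w|$ is bounded by a function in $L^1(I)$.

Let $t$ be such that $v(t)\in W^{1,p}(B)$ and $\A(t)\in L^{p/(p-1)}(B)$. If $w_i\to w$ in $\K$, then $P(v(t),w_i)\to P(v(t),w)$ uniformly, and by \eqref{DP} weakly in $W^{1,p}(B)$. So $w\mapsto d_w(t)$ is continuous. As each $d_w$ is measurable, $t\mapsto(d_w(t))_{w\in\K}$ is a Bochner integrable map into the separable Banach space $C^0(\K)$.

By \eqref{primitive} and Lebesgue's differentiation theorem for Bochner integrals, there is a single null set outside of which $e_w'(t)=d_w(t)$ for \emph{all} $w\in\K$. Moreover, $|e(t_2)-e(t_1)|\le\int_{t_1}^{t_2}\sup_w|d_w|\,dt$ for $t_1<t_2$, so $e$ is absolutely continuous.

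Take $t$ outside this null set such that $e'(t)$ exists, and let $w$ be a minimizer at time $t$. The function $e_w-e$ is nonnegative and vanishes at $t$. Therefore,
\begin{equation}\label{envelope}
e'(t)=d_w(t).
\end{equation}

\smallskip\noindent\textbf{Step 2: Estimates on a time slice.}
With these $t$ and $w$, let $\psi=v-P(v,w)$ and $O(t)=\{x\in B:W(x,t)>\lambda\}$. By Proposition~\ref{prop:trunc}, $w=v$ a.e. in $B\setminus O(t)$. Thus $H(v,w)$ and $\psi$ vanish a.e. in this set, and so does $D\psi$.

Let $Z=W^{p-1}(\lambda+V)+F^p$. In $O(t)$, each of $\lambda$, $V$, $|Dv|$ is at most $W$. There \eqref{structure}, \eqref{DP} and Young's inequality give
\begin{align*}
\A\cdot D\psi&\ge\nu|Dv|^p-F^p-\big(L|Dv|^{p-1}+F^{p-1}\big)\Big(\frac\nu{2L}|Dv|+c\lambda\Big)\ge\frac\nu4|Dv|^p-cZ,\\
|\A||\psi||D\eta|&\le c\big(W^{p-1}+F^{p-1}\big)\frac{|v|+k}{(b-a)R}\le c\big(W^{p-1}+F^{p-1}\big)(V+\lambda)\le cZ,\\
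H(v,w)&\le c\big(|v|^{q+1}+k^{q+1}\big)\le c(b-a)S\,(V^p+\lambda^p)\le c(b-a)S\,Z.
\end{align*}
Together with \eqref{envelope}, these show that for a.e. $t\in I$
\[
e'(t)+\frac\nu4\int_{O(t)}\eta|Dv|^p\,dx\le c\int_{O(t)}Z\,dx,\qquad0\le e(t)\le c(b-a)S\int_{O(t)}Z\,dx.
\]
The minimizer does not appear in these inequalities, so its dependence on $t$ is irrelevant. Multiply the first one by $\zeta$ and integrate over $I$. Since $\int_I\zeta e'\,dt=-\int_I\zeta'e\,dt$ and $|\zeta'|\le\frac1{(b-a)S}$, the second one completes the proof.
\end{proof}

\section{Estimate for the Solution}\label{sec:sol}
We now show that for $m\ge m_c$ the solution has the extra integrability which has to be assumed for $m<m_c$. Let
\[
r=p\,\frac{n+q+1}n,\qquad\kappa_o=\frac\nu{2L}.
\]
By the parabolic Sobolev embedding \cite[Chapter~I, Proposition~3.1]{DiB}, every weak solution satisfies $|v|\in L^r_\loc(E_T)$. We always have $r>p$, and $m\ge m_c$ is equivalent to $r\ge q+1$. For $m=m_c$ we have $r=q+1$, so the embedding alone gains nothing.

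\begin{proposition}\label{prop:sol}
Let $m\ge m_c$ and $1<s\le1+\kappa_o/r$. If $u$ is a local, weak solution to \eqref{system}--\eqref{structure} with $F\in L^{ps}_\loc(E_T)$, then $|v|^{q+1}+|v|^p\in L^s_\loc(E_T)$.
\end{proposition}

\begin{proof}
If $p\ge n$, then $r\ge p+q+1\ge s\max\{p,q+1\}$, and the embedding suffices. Let $p<n$ and $\beta=p/n$. We prove that $|v|\in L^{rs}_\loc(E_T)$. Fix $Q_{2S,2R}\Subset E_T$. In this proof, $C$ may also depend on $R$, $S$, $s$, and the norms of $v$ in $L^r(Q_2)$ and of $F$ in $L^{ps}(Q_2)$.

\smallskip\noindent\textbf{Step 1: A weighted inequality.}
For $0<\kappa\le\kappa_o$ and $l\ge1$ let $\phi_l=\min\{1,|v|/l\}^\kappa$. The map $v\mapsto\phi_lv$ is Lipschitz. As a function of $u$, it is the gradient of the convex function
\[
\Hc(u)=\int_0^{|u|}\sigma^m\min\{1,\sigma^m/l\}^\kappa\,d\sigma\sim|v|^{q+1}\phi_l.
\]
Since $|D(\phi_lv)-\phi_lDv|\le\kappa\phi_l|Dv|$, the choice of $\kappa_o$ ensures that
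\[
\A\cdot D(\phi_lv)\ge\Big(\frac\nu4|Dv|^p-cF^p\Big)\phi_l.
\]
Apply Lemma~\ref{lem:chain} with the cut-off function $\eta^p$, multiply by $\zeta$, and integrate in time. By Young's inequality and $|v|^{q+1}+|v|^p\le2(|v|^r+1)$, we obtain
\begin{align*}
\sup_t\int_{B_{bR}}\zeta\eta^p|v|^{q+1}\phi_l\,dx&+\iint_{Q_b}\zeta\eta^p|Dv|^p\phi_l\,dxdt\\
&\le\frac C{(b-a)^p}\iint_{Q_b}(|v|^r+1+F^p)\phi_l\,dxdt.
\end{align*}
Let $g=\eta|v|\phi_l^{1/p}$, so that $|Dg|^p\le c(\eta^p|Dv|^p+|D\eta|^p|v|^p)\phi_l$. As $r=p+\beta(q+1)$, the inequalities of H\"older and Sobolev give, on a.e. time slice,
\[
\int_{B_{aR}}|v|^r\phi_l^{1+\beta}dx\le c\int_{B_{bR}}|Dg|^pdx\,\bigg(\int_{B_{aR}}|v|^{q+1}\phi_l\,dx\bigg)^\beta.
\]
Integrating in time, we conclude that
\begin{equation}\label{moser}
\iint_{Q_a}|v|^r\phi_l^{1+\beta}dxdt\le\bigg[\frac C{(b-a)^p}\iint_{Q_b}(|v|^r+1+F^p)\phi_l\,dxdt\bigg]^{1+\beta}.
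\end{equation}

\smallskip\noindent\textbf{Step 2: A first gain.}
Take $\kappa=r(s-1)/s$. By H\"older's inequality,
\[
\iint_{Q_2}(1+F^p)\phi_l\,dxdt\le l^{-\kappa}\iint_{Q_2}(1+F^p)|v|^\kappa dxdt\le Cl^{-\kappa}.
\]
For $l_0\ge2$ to be chosen and $i\geq 0$, set
\[
l_i=l_0^{(1+\beta)^i},\qquad X_i=l_i^{-\kappa}+\iint_{Q_{1+2^{-i}}}|v|^r\phi_{l_i}\,dxdt.
\]
Where $|v|\ge1$ we have $\phi_{l_{i+1}}\le\phi_{l_i}^{1+\beta}$, and elsewhere $|v|^r\phi_{l_{i+1}}\le l_i^{-\kappa(1+\beta)}$. Hence \eqref{moser} gives $X_{i+1}\le C^{i+1}X_i^{1+\beta}$, with $C\geq 1$ independent of $l_0$. By induction,
\[
X_i\le(C_*X_0)^{(1+\beta)^i},\qquad C_*=\prod_{j\ge1}C^{j(1+\beta)^{-j}}<\infty.
\]
By dominated convergence, $X_0\to0$ as $l_0\to\infty$. Fix $l_0$ such that $C_*X_0\le\frac12$, and let $\alpha=\log2/\log l_0$. Then
\[
\iint_{Q_1\cap\{|v|\ge l_i\}}|v|^r\,dxdt\le l_i^{-\alpha}\qquad\text{for all }i\ge0.
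\]
Summing over the sets $\{l_i\le|v|<l_{i+1}\}$, we find that $|v|\in L^{r+\kappa_1}(Q_1)$ whenever $0<\kappa_1<\alpha/(1+\beta)$.

\smallskip\noindent\textbf{Step 3: Conclusion.}
Suppose that $|v|\in L^{r+\kappa}_\loc(Q_1)$ for some $0<\kappa\le r(s-1)$. Then $\kappa\le\kappa_o$ and $\frac{\kappa s}{s-1}\le r+\kappa$, so that $F^p|v|^\kappa\in L^1_\loc(Q_1)$. Use \eqref{moser} on cylinders compactly contained in $Q_1$, multiply by $l^{\kappa(1+\beta)}$, and let $l\to\infty$. This yields $|v|\in L^{r+\kappa(1+\beta)}_\loc(Q_1)$. Starting from Step~2, finitely many repetitions give $|v|\in L^{rs}_\loc(Q_1)$. The cylinder was arbitrary, so the proof is complete.
\end{proof}

\section{Higher Integrability}

\begin{thm}[General cylinders]\label{thm:quant}
Let $m>0$ and $p>1$. There are $\eps_1>0$ and $c$, depending only on the data, such that every local, weak solution to \eqref{system}--\eqref{structure} satisfies
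\[
\iint_{Q_{S,R}}|Du^m|^{ps}\,dxdt\le c\iint_{Q_{2S,2R}}\bigg(\frac{|u|^{m+1}}S+\frac{|u|^{mp}}{R^p}+F^p\bigg)^s dxdt
\]
for all $1<s\le1+\eps_1$ and all cylinders $Q_{2S,2R}\Subset E_T$.
\end{thm}

\begin{proof}
Denote the integral on the right by $X$. We may assume that it is finite. Let $\eps=p(s-1)$, and suppose that $\eps\le1$. For $j>0$ let
\[
\varphi(y)=y^p\min\{y,j\}^\eps,\qquad\Phi(a)=\iint_{Q_a}\varphi(|Dv|)\,dxdt.
\]
Since $|Dv|\in L^p(Q_2)$, the function $\Phi$ is bounded on $[1,2]$.

We have $y\varphi'(y)\le(p+1)\varphi(y)$, and $\varphi(y)/y^p$ is nondecreasing. For $g\ge0$, the weak type estimate $|\{Mg>y\}|\le\frac cy\int_{\{g>y/2\}}g\,dx$ therefore gives
\begin{equation}\label{maximal}
\int\varphi(Mg)\,dx\le c\int g\int_0^{2g}\frac{\varphi(y)}{y^2}\,dy\,dx\le c\int\varphi(g)\,dx,
\end{equation}
with $c$ independent of $j$ and $\eps$.

Fix $1\le a<b\le2$, take $V,W$ from \eqref{VW}, and let $W_j=\min\{W,j\}$. Multiply the estimate of Proposition~\ref{prop:level} by $\eps\lambda^{\eps-1}$, and integrate over $\lambda\in(0,j)$. By Fubini's theorem and $|Dv|\le W$,
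\[
\Phi(a)\le\iint_{Q_a}|Dv|^pW_j^\eps\,dxdt\le c\iint_{Q_b}\Big[\eps\,\varphi(W)+\big(W^{p-1}V+F^p\big)W_j^\eps\Big]dxdt.
\]
Let $\sigma\in(0,1)$. Distinguishing whether or not $V+F\le\sigma W$, we see that
\[
\big(W^{p-1}V+F^p\big)W_j^\eps\le\sigma\varphi(W)+2\sigma^{-p}(V+F)^{ps}.
\]
Moreover, \eqref{maximal} on each time slice gives
\[
\iint_{Q_b}\varphi(W)\,dxdt\le c\,\Phi(b)+\iint_{Q_b}V^{ps}\,dxdt.
\]
Since $ps\le p+1$, we arrive at
\[
\Phi(a)\le c_1(\eps+\sigma)\,\Phi(b)+\frac{c\,\sigma^{-p}}{(b-a)^{p+1}}\,X,
\]
where $c_1\ge1$ depends only on the data. Choose $\sigma=\frac1{4c_1}$ and $\eps_1=\frac1{4pc_1}$, so that $c_1(\eps+\sigma)\le\frac12$. The iteration lemma yields $\Phi(1)\le cX$. The claim follows by monotone convergence as $j\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\eps_o=\min\{\eps_1,\kappa_o/r\}$. We have $|v|^{q+1}+|v|^p\in L^s_\loc(E_T)$. In case (i) this is Proposition~\ref{prop:sol}. In case (ii) it follows from the assumption, because $m<m_c$ implies $q+1>p$. Theorem~\ref{thm:quant} now gives $|Dv|\in L^{ps}_\loc(E_T)$.
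\end{proof}

\section{Sharpness in the Sub-Critical Range}\label{sec:sharp}
Let $N=1$ and $0<m<m_c$. Then
\[
\alpha:=\frac{q+1-p}p>0,\qquad s_*=\frac{n\alpha}{q+1}>1.
\]
Fix an open ball $E\supset[0,1]^n$. We use the following existence result, see \cite{BDMS} and \cite[Section~4]{BDGLS}. For every nonnegative $v_o\in W_0^{1,p}(E)\cap L^{q+1}(E)$ there is a nonnegative
\[
v\in C^0\big([0,1];L^{q+1}(E)\big)\cap L^p\big(0,1;W_0^{1,p}(E)\big),\qquad v(\cdot,0)=v_o,
\]
such that $u=v^q$ is a weak solution to \eqref{model}.

The next lemma shows that a peak of height $h$ and width $h^{-\alpha}$ survives for a time independent of $h$, whatever the initial datum is elsewhere.

\begin{lemma}\label{lem:peak}
There are $T\in(0,1)$ and $c$, depending only on $n,m,p$, with the following property. Let $v$ be as above, $h>0$, $\rho=h^{-\alpha}$, and $B_{8\rho}(y)\subset E$. If $v_o(x)=h(1-|x-y|/\rho)_+$ in $B_{8\rho}(y)$, then
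\[
\frac1{|B_{4\rho}|}\int_{B_{4\rho}(y)}|Dv(x,t)|\,dx\ge c^{-1}h^{\frac{q+1}p}\qquad\text{for a.e. }t\in(0,T).
\]
\end{lemma}

\begin{proof}
Since $h^{q+1-p}\rho^p=1$, the equation is invariant under $v\mapsto h^{-1}v(y+\rho x,t)$. Also $h/\rho=h^{(q+1)/p}$. We may thus assume $y=0$ and $h=\rho=1$.

Take $\eta\in C_0^\infty(B_8;[0,1])$ with $\eta=1$ on $B_4$. Let $\ell=(q+1)/\alpha>p$, so that $(\ell-p)\frac{q+1}p=\ell$. Lemma~\ref{lem:chain} with $\Psi(v)=v$ and Young's inequality give
\[
\frac q{q+1}\frac d{dt}\int\eta^\ell v^{q+1}dx+\frac12\int\eta^\ell|Dv|^pdx\le c\int_{B_8}\eta^{\ell-p}v^pdx\le\int\eta^\ell v^{q+1}dx+c.
\]
By Gronwall's lemma,
\begin{equation}\label{peak-energy}
\sup_{0\le t\le1}\int_{B_4}v^{q+1}dx+\int_0^1\!\!\int_{B_4}|Dv|^p\,dxdt\le c.
\end{equation}
Hence \eqref{slices} and H\"older's inequality yield, for $\phi\in C_0^\infty(B_4)$,
\begin{equation}\label{mass}
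\bigg|\int_{B_4}\big(v^q(t)-v_o^q\big)\phi\,dx\bigg|\le c\,t^{1/p}\|D\phi\|_\infty.
\end{equation}

First choose $0\le\phi\le1$ with $\phi=1$ on $B_1$. For small $T$ we get $\int_{B_4}v^q(t)\,dx\ge c^{-1}$ for all $t\le T$. On the other hand, for any $\theta>0$, \eqref{peak-energy} gives
\[
\int_{B_4}v^q(t)\,dx\le c\,\theta^q+c\,\big|B_4\cap\{v(t)>2\theta\}\big|^{\frac1{q+1}}.
\]
So there is $\theta=\theta(n,m,p)>0$ such that $|B_4\cap\{v(t)>2\theta\}|\ge\theta$ for all $t\le T$.

Next choose $\phi\ge0$ vanishing on $B_1$, with $\phi=1$ on $B_3\setminus B_2$. Then \eqref{mass} gives $\int_{B_3\setminus B_2}v^q(t)\,dx\le c\,t^{1/p}$. After reducing $T$, we have $v(t)\le\theta$ on at least half of $B_3\setminus B_2$, for all $t\le T$.

On one of these two sets, $v(t)$ differs by at least $\theta/2$ from its mean value over $B_4$. Poincar\'e's inequality gives $\int_{B_4}|Dv(t)|\,dx\ge c^{-1}$ for a.e. $t\in(0,T)$.
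\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
For $j\ge1$ let
\[
h_j=2^j,\qquad\rho_j=h_j^{-\alpha},\qquad N_j=\big\lfloor j^{-2}h_j^{-(q+1)s}\rho_j^{-n}\big\rfloor.
\]
The condition $s<s_*$ means $(q+1)s<n\alpha$, so $N_j\to\infty$. Hence, for all $j$ larger than some $j_o$,
\begin{equation}\label{count}
\tfrac12j^{-2}\le N_j\,\rho_j^n\,h_j^{(q+1)s}\le j^{-2}.
\end{equation}
For large $j$, the slab $(\frac1{j+1},\frac1j)\times(0,1)^{n-1}$ contains at least $c^{-1}j^{-2}\rho_j^{-n}\ge N_j$ disjoint balls of radius $8\rho_j$. Enlarging $j_o$, we select in each slab with $j>j_o$ such balls $B_{8\rho_j}(y_{ij})$, $1\le i\le N_j$. Define
\[
v_o(x)=\sum_{j>j_o}\sum_{i=1}^{N_j}h_j\Big(1-\frac{|x-y_{ij}|}{\rho_j}\Big)_+.
\]
By \eqref{count} and $(h_j/\rho_j)^p=h_j^{q+1}$, we have $v_o\in L^{(q+1)s}(E)\cap W_0^{1,p}(E)$. Let $u=v^q$ be a solution with this initial datum.

Apply Lemma~\ref{lem:chain} with $\eta\equiv1$, $\Psi(v)=\min\{|v|,l\}^{(q+1)(s-1)}v$ and $\Hc(0)=0$. As $\Psi$ is nondecreasing, $\int_E\Hc(u(t))\,dx$ is nonincreasing in $t$. Letting $l\to\infty$, we obtain
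\[
\int_Eu(t)^{(m+1)s}\,dx\le\int_Ev_o^{(q+1)s}\,dx<\infty\qquad\text{for all }t\in[0,1].
\]
Finally, let $T$ be given by Lemma~\ref{lem:peak}. For a.e. $t\in(0,T)$ its conclusion holds in all the selected balls at once. For such $t$ and every $\sigma>s$, Jensen's inequality and \eqref{count} give
\[
\int_{[0,1]^n}|Dv(t)|^{p\sigma}dx\ge c^{-\sigma}\sum_{j>j_o}N_j\rho_j^nh_j^{(q+1)\sigma}\ge\frac{c^{-\sigma}}2\sum_{j>j_o}\frac{2^{j(q+1)(\sigma-s)}}{j^2}=\infty.\qedhere
\]
\end{proof}

\end{document}
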